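# Mean-field limit to the 2d Vlasov–Poisson equation from arbitrary configurations with exponentially small cut-off

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Newtonian particles in the plane with repulsive Coulomb interaction, cut off at distance $\varepsilon$. We prove that every configuration at weak distance $\delta$ from a smooth density, with moderate velocities, follows the Vlasov–Poisson equation on any finite time interval, provided $\exp(-\delta^{-c})\le\varepsilon\le\delta$. No independence and no spacing between particles are assumed. The lower bound on $\varepsilon$ is optimal up to the value of $c$. The proof rests on compensated integrability, localized in velocity.

## 1. Introduction

This paper derives the planar repulsive Vlasov–Poisson equation from Newton's equations without using any randomness. The equation reads

$$
\partial_t f+V\cdot\nabla_X f+E\cdot\nabla_V f=0,\qquad E=K*\int f\,dV,\qquad K(X)=\frac{X}{|X|^2},\tag{1.1}
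$$

where $Z=(X,V)\in\mathbb R^2\times\mathbb R^2$. The particle system is

$$
\dot X_i=V_i,\qquad \dot V_i=\sum_{j=1}^N M_jK_\varepsilon(X_i-X_j),\qquad K_\varepsilon(X)=\frac{X}{\max(|X|,\varepsilon)^2}.\tag{1.2}
$$

The masses $M_j>0$ have sum one, and the force is exactly Coulombian beyond distance $\varepsilon$. The *empirical measure* is $\mu_t=\sum_iM_i\delta_{Z_i(t)}$.

For Lipschitz forces, Dobrushin's theorem says that $\mu_t$ is close to $f_t$ whenever $\mu_0$ is close to $f_0$, however the particles are arranged. It is a classical question how much of this survives for the Coulomb force. The difficulty appears in the identity

$$
\frac d{dt}\langle\mu_t,\phi\rangle=\langle\mu_t,V\cdot\nabla_X\phi\rangle+\frac12\sum_{i,j}M_iM_jK_\varepsilon(X_i-X_j)\cdot\big(\nabla_V\phi(Z_i)-\nabla_V\phi(Z_j)\big).
$$

The summand has size $|V_i-V_j|/|X_i-X_j|$, and weak closeness gives no information at small distances. We show that Dobrushin's conclusion nevertheless holds in the plane, down to cut-offs that are exponentially small in a power of the initial error.

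### 1.1. Related works

The theory for Lipschitz forces is due to Braun and Hepp [1] and Dobrushin [4]. Applied to (1.2), it requires $\varepsilon$ to exceed a negative power of $\log(1/\delta)$, where $\delta$ is the initial error.

For singular forces and deterministic data, Hauray and Jabin [11, 12] treated $|K|\le C|X|^{-\alpha}$ with $\alpha<1$, under spacing conditions. In dimension at least two, the deterministic results known to us for the Coulomb force need a cut-off no smaller than the initial discretization scale [10, 12, 14]. The exception is the theorem of Duerinckx and Serfaty [17], which has no cut-off but concerns monokinetic data.

Much more is known for independent random data. After Lazarovici and Pickl [15], Feistl-Held and Pickl [8] reached the cut-off $N^{-2}$ in the plane. Duerinckx and Jabin [6, 7] then removed the planar cut-off, and He and Lin [13] removed it in dimension three for short times. These theorems hold with high probability, so they say nothing about a prescribed configuration such as a lattice.

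Our proof uses several existing ideas. Density bounds at a mesoscopic scale are central in [11]. Uniform control of a mollified empirical measure through a mild formulation is used for Brownian vortices by Flandoli, Olivera and Simon [9]. Nguyen and Serfaty [16] use mollification at all scales for first-order systems. Our two-particle convexity estimate is a version of the interaction Morawetz inequality [3]. The determinant inequality, with its proof by optimal transport, is Serre's compensated integrability [18], which he applied to hard spheres in [19]. The new step is to localize these two estimates in velocity, although the total force on a particle is not controlled.

### 1.2. Notations and results

- The bounded Lipschitz distance is $d(\mu,\nu)=\sup\{\langle\mu-\nu,\phi\rangle:\ |\phi|\le1,\ \operatorname{Lip}\phi\le1\}$.
- In any dimension, $\zeta$ is a fixed smooth radial function with values in $[0,1]$, equal to $1$ on $B(0,1/2)$ and supported in $B(0,1)$.
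- The mollifier $\Theta_h$ is the probability density on $\mathbb R^4$ proportional to $\zeta(\cdot/h)$.
- We set $\langle V\rangle=(1+|V|^2)^{1/2}$, $w(Z)=\langle V\rangle^{-4}$ and $x\wedge u=x_1u_2-x_2u_1$.
- Constants $C$ depend only on $f$ and $T$, and may change from line to line.

**Assumption 1.1.** The time $T>0$ is arbitrary, $f_0\in C_c^\infty(\mathbb R^4)$ is a probability density, and $f$ is the smooth compactly supported solution of (1.1) on $[0,T]$, see [20].

**Theorem 1.2.** *There exist $c,\delta_0>0$, depending only on $f$ and $T$, with the following property. Let $0<\delta\le\delta_0$. Consider (1.2) with any $N$, any masses, and any initial data and cut-off such that*

$$
d(\mu_0,f_0)\le\delta,\qquad \max_i|V_i(0)|\le\delta^{-c},\qquad \exp(-\delta^{-c})\le\varepsilon\le\delta.\tag{1.3}
$$

*Then, for all $t\in[0,T]$,*

$$
d(\mu_t,f_t)\le\delta^c,\qquad \|\Theta_{\delta^{2c}}*\mu_t-f_t\|_{L^\infty}\le\delta^c.\tag{1.4}
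$$

Since $K_\varepsilon=K$ outside $B(0,\varepsilon)$, we obtain a statement about point charges.

**Corollary 1.3.** *Consider the system with the exact force $K$, under the first two conditions in (1.3). Then (1.4) holds on $[0,T]$ for as long as all interparticle distances remain at least $\exp(-\delta^{-c})$.*

A restriction of this form is necessary.

**Proposition 1.4.** *There are configurations of $N\to\infty$ equal masses, with bounded velocities and $d(\mu_0,f_0)\le CN^{-1/4}$, such that for any cut-offs $\varepsilon\le e^{-N}$,*

$$
\liminf_{N\to\infty}\ \sup_{t\le T}d(\mu_t,f_t)>0 .
$$

**Remark 1.5.** If $\delta=N^{-a}$ with $a>0$, Theorem 1.2 allows every cut-off between $\exp(-N^{ac})$ and $N^{-a}$. Thus the deterministic particle method converges without any overlap between blobs. The theorem also applies to random data with arbitrary correlations, on the event (1.3).

**Remark 1.6.** We use repulsion in an essential way, and we do not optimize $c$. Corollary 1.3 is conditional, so it does not contain the theorem of [6] for independent data.

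Section 2 reduces the theorem to one short-time estimate, which is proved in Section 3. Proposition 1.4 is proved in Appendix A.

## 2. Strategy of the proof of Theorem 1.2

The argument has three steps.

1. We measure $\mu_t-f_t$ uniformly, at all scales above a length $\eta$. This controls the mass of each cell of size $\eta$, and the force from distances larger than $\eta$.
2. We show that shorter distances displace the measure at speed $O(\eta)$ only, whatever happens inside the cells.
3. We insert this bound in the mild formulation and let $\eta$ grow slowly with time.

### 2.1. Closeness at a given scale

Let $\mathcal T(Z_0,\rho)$ be the set of smooth $\phi$ supported in $B(Z_0,\rho)$ with $|D^n\phi|\le\rho^{-4-n}$ for $n\le5$. We call $\mu_t$ *$\eta$-close* if

$$
|\langle\mu_t-f_t,\phi\rangle|\le\frac\eta\rho\,w(Z_0)\qquad\text{for all }Z_0\in\mathbb R^4,\ \rho\in[\eta,1],\ \phi\in\mathcal T(Z_0,\rho).\tag{2.1}
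$$

The long-range field is

$$
E^\eta(t,X)=\sum_jM_j\Big(1-\zeta\Big(\frac{X-X_j}{\eta}\Big)\Big)K(X-X_j).
$$

**Lemma 2.1.** *If $\mu_t$ is $\eta$-close and $\eta\le1/4$, then*

$$
\mu_t(B(Z_0,\eta))\le C\eta^4w(Z_0),\qquad \|E^\eta(t)-E(t)\|_\infty\le C\eta\log\frac1\eta,\qquad d(\mu_t,f_t)\le C\sqrt\eta .
$$

*Proof.* Let $\rho\in[\eta,1]$ and $|D^n\phi|\le\rho^{-n}$ for $n\le5$. A partition of unity at scale $\rho$ gives

$$
|\langle\mu_t-f_t,\phi\rangle|\le C\frac\eta\rho\int_{\operatorname{supp}\phi+B(0,2\rho)}w\,dZ.\tag{2.2}
$$

The first claim follows, since $f\le Cw$.

Fix a smooth compactly supported $0\le\chi\le1$, equal to $1$ on all the supports of the $f_t$. Both measures have mass one, so

$$
\langle\mu_t,1-\chi\rangle=\langle f_t-\mu_t,\chi\rangle\le C\eta .
$$

Split $(1-\zeta(\cdot/\eta))K$ into $O(\log(1/\eta))$ dyadic pieces and a remainder that is bounded with its derivatives. By (2.2), the piece at scale $\rho$ contributes at most $C\rho^{-1}(\eta/\rho)\rho^2=C\eta$ to $E^\eta-E$. The remainder also contributes $C\eta$, after splitting with $\chi$. The part of $E$ coming from distances below $\eta$ is $O(\eta)$. This proves the second claim.

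For the third, multiply a bounded Lipschitz function by $\chi$, mollify at scale $\sqrt\eta$, and use (2.2). ∎

### 2.2. The equation in mild form

Let $\mathcal Z_{t,s}$ be the flow of $(V,E)$ from time $s$ to time $t$. It preserves volume, changes velocities by at most $C$, and has bounded derivatives of every positive order. Given $t$ and $\phi$, set $\phi_s=\phi\circ\mathcal Z_{t,s}$. Since $\langle f_s,\phi_s\rangle$ is constant,

$$
\langle\mu_t-f_t,\phi\rangle=\langle\mu_0-f_0,\phi_0\rangle+\big[\langle\mu_s,\phi_s\rangle\big]_{s=0}^{s=t}.\tag{2.3}
$$

**Proposition 2.2.** *There exist $C_0,\eta_*>0$ and $c_0\in(0,1]$, depending only on $f$ and $T$, with the following property. Let $\eta\le\eta_*$ and $\exp(-\eta^{-c_0})\le\varepsilon\le\eta/2$. Suppose that $\mu_s$ is $\eta$-close on an interval $J=[t_0,t_1]\subset[0,T]$ of length at most $\eta^{1/4}$. Then, for $t\in[0,T]$, $\rho\in[\eta/2,1]$ and $\phi\in\mathcal T(Z_0,\rho)$,*

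$$
\Big|\big[\langle\mu_s,\phi_s\rangle\big]_{s=t_0}^{s=t_1}\Big|\le C_0\,\eta^{1/4}\log\frac1\eta\cdot\frac\eta\rho\,w(Z_0).
$$

### 2.3. Conclusion

Set $A=8C_0$, $c=c_0e^{-AT}/30$ and $\eta(t)=\delta^{e^{-At}/6}$, so that $\dot\eta=A\eta\log(1/\eta)$. Define

$$
Q(t)=\sup\Big\{\frac{\rho\,|\langle\mu_t-f_t,\phi\rangle|}{\eta(t)w(Z_0)}:\ Z_0\in\mathbb R^4,\ \rho\in[\eta(t),1],\ \phi\in\mathcal T(Z_0,\rho)\Big\}.
$$

For a given configuration, both measures depend continuously on time and remain in a compact set. Hence $Q$ is continuous. We take $\delta$ small throughout.

The initial term in (2.3) is at most $C\rho^{-5}\delta$, and it vanishes unless $w(Z_0)\ge\delta^{4c}/C$. Its contribution to $Q(t)$ is thus at most $C\delta^{1-4c}\eta(0)^{-5}\le1/8$. In particular $Q(0)\le1/8$.

Suppose $Q\le1$ on $[0,t]$. Put $s_0=0$ and $s_{n+1}=\min\{t,\ s_n+(2\eta(s_n))^{1/4}\}$. On $[s_n,s_{n+1}]$ we have $\eta(s)\le2\eta(s_n)$. By (1.3) and the choice of $c$, Proposition 2.2 applies there with parameter $2\eta(s_n)$. Each step except the last contributes at most

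$$
\frac{2C_0}{\eta(t)}(s_{n+1}-s_n)\,\eta(s_n)\log\frac1{\eta(s_n)}\le\frac{2C_0}{A}\,\frac{\eta(s_{n+1})-\eta(s_n)}{\eta(t)}
$$

to $Q(t)$. These terms sum to at most $1/4$, and the last step contributes at most $1/8$. Therefore $Q(t)\le1/2$.

By continuity, $Q\le1$ on $[0,T]$. Since $\eta(T)\le\delta^{5c}$, Lemma 2.1 and (2.1) give (1.4). ∎

## 3. Technical proofs

We now prove Proposition 2.2, and assume its hypotheses. Put

$$
L=\eta^{-c_0},\qquad\tau=\eta^{1/4}.
$$

We write $a\lesssim b$, or $a=O^*(b)$, if $|a|\le L^Cb$ for small $\eta$, with an exponent $C$ independent of $c_0$. Only finitely many such exponents occur. We choose $c_0$ so that $L^C\le\tau^{-1/10}$ for each of them, and then choose $\eta_*$ small. In particular $\log(1/\eta)\le L$.

### 3.1. Scaling and the interaction density

A *frame* is a characteristic $\bar Z=(\bar X,\bar V)$ of $(V,E)$. In a frame, set

$$
z_i=(x_i,v_i)=\frac{Z_i-\bar Z}{\eta},\qquad m_i=\frac{M_i}{\eta^4},\qquad x_{ij}=x_i-x_j,\qquad u_{ij}=v_i-v_j .
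$$

Let $b_0=\varepsilon/\eta\in[e^{-L}/\eta,1/2]$, $r(x)=\max(|x|,b_0)$ and $\kappa=\zeta/r^2$. We write $r_{ij},\kappa_{ij}$ for their values at $x_{ij}$.

A pair with $|x_{ij}|\le1$ is *slow*, written $i\sim j$, if $|u_{ij}|\le1$. Otherwise it is *fast*. Sums over pairs are over ordered pairs. The equations become $\dot x_i=v_i$ and

$$
\dot v_i=g_i+F_i+\eta^2\sum_{j\sim i}m_j\kappa_{ij}x_{ij},\qquad F_i=\eta^2\sum_{j\ \mathrm{fast}}m_j\kappa_{ij}x_{ij},\tag{3.1}
$$

where $g_i=(E^\eta(X_i)-E(\bar X))/\eta$. By Lemma 2.1, $|g_i|\le C(L+|x_i|)$.

For $U\in\mathbb R^2$ let $w_U=\langle\bar V(t_0)+\eta U\rangle^{-4}$. On $J$, Lemma 2.1 gives

$$
\sum_{|z_i-(y,U)|\le1}m_i\le Cw_U,\qquad\text{and so}\qquad\sum_{j\sim i}m_j\le C.\tag{3.2}
$$

Summing over $U\in\mathbb Z^2\setminus\{0\}$, we have in every frame

$$
\sum_Uw_U^{3/4}\le\frac C{\eta^2},\qquad\sum_U\frac{w_U^{3/4}}{|U|}\le\frac C\eta,\qquad\sum_U\frac{w_U}{|U|^2}\le CL.\tag{3.3}
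$$

All errors will be measured by the following density, which does not depend on the frame:

$$
\begin{aligned}
e_i=1&+\sum_{|x_{ij}|\le2}m_j\frac{q_{ij}}{r_{ij}}+\eta\sum_{j\sim i}m_j\kappa_{ij}|x_{ij}\wedge u_{ij}|\\
&+\eta^2\sum_{j\sim i}\ \sum_{|x_{il}|\le2,\ |u_{il}|\le1}m_jm_l\frac{\kappa_{ij}|x_{ij}|^2}{r_{il}+|x_{ij}|},
\end{aligned}\tag{3.4}
$$

where

$$
q_{ij}=\frac{|u_{ij}|^2}{1+|u_{ij}|^4}+\frac{\eta^2}\tau\langle V_j\rangle\mathbf 1_{|u_{ij}|>1}.
$$

Note that $|F_i|\le\tau e_i$. Define

$$
\mathcal E=\sup_{\text{frames}}\ \frac1{w_0}\int_J\sum_{|z_i|\le1}m_ie_i\,dt .
$$

**Proposition 3.1.** *We have $\mathcal E\lesssim1$.*

For a given configuration the $e_i$ are bounded. By (3.2), $\mathcal E$ is therefore continuous in $t_1$, and it vanishes when $t_1=t_0$. So it suffices to prove the proposition under the hypothesis

$$
\mathcal E\le\tau^{-1/2},
$$

which we assume from now on.

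We record two elementary facts. First, for $1\le\varrho\le1/\eta$,

$$
\int_J\sum_{|z_i-(0,U)|\le\varrho}m_ie_i\,dt\le C\varrho^4(1+\tau|U|)\,w_U\,\mathcal E.\tag{3.5}
$$

Indeed, split $J$ into at most $1+\tau|U|$ intervals of length at most $1/|U|$. In the frame, characteristics satisfy $\dot x=v$ and $|\dot v|\le C|x|$. On each interval, the ball in (3.5) is thus covered by $C\varrho^4$ unit tubes around characteristics.

Second, call a $C^1$ kernel $y(x,x')$ *tame* if it vanishes for $|x-x'|\ge1$ and satisfies $|y|\lesssim1$, $|\nabla y|\lesssim1/r(x-x')$. Using the gradient bound when $|x_{ij}|\le r_{il}/2$, and the uniform bound otherwise, we get

$$
|y(x_i,x_l)-y(x_j,x_l)|\lesssim\frac{|x_{ij}|}{r_{il}+|x_{ij}|}\mathbf 1_{|x_{il}|\le2}\qquad(i\sim j).\tag{3.6}
$$

Consequently,

$$
\eta^2\sum_{j\sim i}\sum_lm_jm_l\,\kappa_{ij}|x_{ij}|\,|y(x_i,x_l)-y(x_j,x_l)|\lesssim e_i.\tag{3.7}
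$$

Here the terms with $|u_{il}|\le1$ are bounded by the last sum in (3.4). The others are bounded by the first sum, using (3.2).

### 3.2. Localization in velocity

The density $e_i$ does not control $\sum_{j\sim i}m_j|u_{ij}|/r_{ij}$, because of radial motion. This sum appears as soon as one differentiates a cut-off in velocity. We cancel it by storing the potential energy of a particle in the covariance of a Gaussian.

Define

$$
\Gamma(s)=\int_0^s\frac{s'\,ds'}{\max(s',b_0)^2},\qquad\gamma(x)=\zeta(x)\frac{\Gamma(|x|)}{|x|^2},\qquad S(x)=L\zeta(x)\,\mathrm{Id}-\gamma(x)\,x\otimes x .
$$

Since $\Gamma(1)\le L$, we have $0\le S\le L\,\mathrm{Id}$, $\gamma\le L\kappa$ and $|\nabla\gamma|\le CL/r^3$. Thus $S(x-x')$ is tame. Direct differentiation, with $u$ split into its parts parallel and orthogonal to $x$, gives

$$
x\cdot\nabla\gamma+2\gamma=\kappa+O^*(1),\qquad u\cdot\nabla S=-\kappa\,x\otimes u+O^*\big(\kappa|x\wedge u|+|u|\big).\tag{3.8}
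$$

Let $H(t,x,v)$ vary at scale $\varrho\ge1$ and be supported in $|v-U|\le C\varrho$. For $0\le\Sigma\le\varrho^2L^{-2}\,\mathrm{Id}$, put

$$
\tilde H(t,z,\Sigma)=\chi(v)\,\mathbb E\,H(t,x,v+\Sigma^{1/2}\xi).
$$

Here $\xi$ is a standard Gaussian vector. The function $\chi$ is a cut-off at scale $\varrho$, equal to $1$ for $|v-U|\le(C+1)\varrho$ and to $0$ for $|v-U|\ge(C+2)\varrho$. Then $\tilde H$ obeys the derivative bounds of $H$, with $\partial_\Sigma$ counted as two derivatives. Moreover

$$
\partial_\Sigma\tilde H=\tfrac12\nabla_v^2\tilde H+O(e^{-L^2/C}).\tag{3.9}
$$

Since $r\ge e^{-L}$, Gaussian tails of this size are smaller than every other error below, and we omit them.

A *profile* of size $R\in[1,\eta^{-1/2}]$ centred at $z_*=(y,U)$, with $|y|\le L^3$, is a function $H$ supported in $B(z_*,CR)$ such that

$$
|\partial_t^kD_z^nH|\le CR^{-n}\qquad(k\le1,\ n\le3).
$$

Let $\theta(v)=\zeta((v-U)/(RL^2))$, and define successively

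$$
\Sigma_i^0=\eta^2\sum_jm_jS(x_{ij}),\qquad\sigma_i=\tilde\theta(v_i,\Sigma^0_i),\qquad\Sigma_i=\eta^2\sum_jm_j\sigma_jS(x_{ij}),\qquad\Phi_i=\tilde H(t,z_i,\Sigma_i).
$$

We take $\varrho=RL^2$ for $\theta$ and $\varrho=R$ for $H$. This is allowed, because (3.2) and (3.3) give $|\Sigma_i^0|\le CL$ and $|\Sigma_i|\lesssim\eta^2R^2$. We call $\Phi$ the *weight* of $H$. At $\Sigma=\Sigma_i$,

$$
|\tilde H-H|+|\partial_t(\tilde H-H)|+R|\nabla_z(\tilde H-H)|\lesssim\eta^2.\tag{3.10}
$$

Evaluating at $(t,z_i,\Sigma_i)$, set

$$
G_i=\nabla_v\tilde H,\qquad G_{ij}=\tfrac12(G_i+G_j),\qquad D_i=\big(\partial_t+v_i\cdot\nabla_x+(g_i+F_i)\cdot\nabla_v\big)\tilde H .
$$

**Lemma 3.2.** *We have*

$$
\dot\Phi_i=D_i+\mathcal X_i+\mathcal R_i,\qquad\mathcal X_i=\eta^2\sum_{j\sim i}m_j\kappa_{ij}\,x_{ij}\cdot G_{ij}.
$$

*All these terms vanish unless $|z_i-z_*|\le CR$, and*

$$
\sum_im_i|\mathcal R_i|\lesssim(\eta R^{-2}+\eta^2R)\sum_{|z_j-z_*|\le RL^3}m_je_j .
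$$

We call $\mathcal X_i$ the *exchange term*. It is antisymmetric in the pair, so for any numbers $h_i$,

$$
\sum_im_ih_i\mathcal X_i=\frac{\eta^2}2\sum_{i\sim j}m_im_j\kappa_{ij}(x_{ij}\cdot G_{ij})(h_i-h_j).\tag{3.11}
$$

*Proof.* **Step 1.** By (3.1),

$$
\dot\Phi_i=D_i+\eta^2\sum_{j\sim i}m_j\kappa_{ij}x_{ij}\cdot G_i+\eta^2\,\partial_\Sigma\tilde H:\sum_jm_j\big(\sigma_j\,u_{ij}\cdot\nabla S(x_{ij})+\dot\sigma_jS(x_{ij})\big).
$$

When $j\sim i$ and $z_i$ lies in the support of $\tilde H$, we have $\sigma_j=1$ up to a Gaussian tail. By (3.8) and (3.9), the slow terms containing $\nabla S$ combine with the slow force into

$$
\eta^2\sum_{j\sim i}m_j\kappa_{ij}x_{ij}\cdot\big(G_i-\tfrac12\nabla_v^2\tilde H\,u_{ij}\big)+O^*\big((\eta R^{-2}+\eta^2)e_i\big).
$$

By Taylor's formula, the vector in parentheses equals $G_{ij}+O(d_{ij})$, where

$$
d_{ij}=|x_{ij}|+|u_{ij}|^2+|\Sigma_i-\Sigma_j| .
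$$

By (3.4) and (3.7),

$$
\sum_{j\sim i}m_j\kappa_{ij}|x_{ij}|\,d_{ij}\lesssim e_i.\tag{3.12}
$$

It follows that

$$
|\mathcal R_i|\lesssim(\eta R^{-2}+\eta^2)e_i+\frac{\eta^2}{R^2}\sum_{j\ \mathrm{fast}}m_j\sigma_j\frac{|u_{ij}|}{r_{ij}}+\frac{\eta^2}{R^2}\Big|\sum_jm_j\dot\sigma_jS(x_{ij})\Big|.\tag{3.13}
$$

In the middle term $1<|u_{ij}|\lesssim R$, so $|u_{ij}|\lesssim R^3q_{ij}$. This term is therefore $O^*(\eta^2Re_i)$.

**Step 2.** The computation leading to (3.13) also applies to $\sigma_j$. Since $\Sigma^0$ contains no velocity weights, the last term of (3.13) is then absent. For the middle term, use $\eta|u_{jl}|\le2\langle V_j\rangle\langle V_l\rangle$. For $|x_j-y|\le CR$, we find that $\dot\sigma_j$ is an exchange term plus

$$
O^*\big((1+\eta^{-1}R^{-2}\langle V_j\rangle)\,e_j\big).\tag{3.14}
$$

Insert this into the last term of (3.13), multiply by $m_i$, and sum over $|z_i-z_*|\le CR$. Only indices with $|z_j-z_*|\le RL^3$ occur.

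By (3.11) and (3.7), the exchange term contributes $O^*(\eta^2\sum_jm_je_j)$. For (3.14), note that the indices $i$ with $|x_{ij}|\le1$ have total mass at most $CR^2w_U$, and that $w_U\langle V_j\rangle\le C$. So (3.14) contributes $O^*((\eta^2+\eta R^{-2})\sum_jm_je_j)$. ∎

### 3.3. Fast pairs

Let $\psi_0(x)=\sum_b(b^2+|x|^2)^{1/2}$, where $b$ ranges over the numbers $2^nb_0\le8$, $n\ge0$. There are at most $CL$ terms. Keeping a term with $r\le b\le2r$ for the lower bound, we get

$$
|\nabla\psi_0|\le CL,\qquad|D^2\psi_0|\le\frac{CL}r,\qquad D^2\psi_0\ge\frac{\mathrm{Id}}{Cr}\quad\text{on }B(0,4).\tag{3.15}
$$

**Lemma 3.3.** *The following hold in every frame.*

*(i) We have*

$$
\int_J\sum_{|z_i|\le1}\ \sum_{|x_{ij}|\le2,\ |v_j|\ge L^2+1}m_im_j\frac{q_{ij}}{r_{ij}}\,dt\le\Big(L^C+\frac CL\mathcal E\Big)w_0 .
$$

*(ii) If $H$ is a profile of size $1$ centred at the origin, then*

$$
\Big|\int_J\sum_im_iH(t,z_i)F_i\,dt\Big|\le C\tau w_0 .
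$$

It is essential that (ii) loses no power of $L$.

*Proof.* **Step 1.** Every profile is a difference of two nonnegative ones, so we assume $H\ge0$. Choose a smooth $\vartheta\ge0$ supported in $B(0,1)$ with $\sum_{U\in\mathbb Z^2}\vartheta(\cdot-U)=1$. For $U\in\mathbb Z^2$ with $|U|\ge L^2$, put

$$
\Pi_U(k)=\int_J\sum_{i,j}m_im_jH(t,z_i)\vartheta(v_j-U)k(x_{ij})\,dt,\qquad N_U=\int_J\sum_{\substack{|z_i|\le C,\ |x_{ij}|\le2\\|v_j-U|\le C}}\frac{m_im_j}{r_{ij}}\,dt .
$$

In $N_U$, the number $q_{ij}$ is comparable to $q_U=|U|^{-2}+\eta^2\tau^{-1}w_U^{-1/4}$. Hence (3.5) gives

$$
\sum_Uq_UN_U\le C\mathcal Ew_0.\tag{3.16}
$$

Choose the first coordinate axis along $-U$. Let $h$ be $C^1$, supported in the unit disc, with $|h|\le CL$ and $|\nabla h|\le CL/r$. We claim that

$$
|\Pi_U(\partial_1h)|\le L^C\big(|U|^{-1}+\tau^{3/2}\big)w_0w_U+\Big(\frac{CL}{|U|}+L^C\eta^2\Big)N_U.\tag{3.17}
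$$

Let $\Phi$ be the weight of $H$, and $\Phi'$ that of $\zeta(x/C)\vartheta(v-U)$ with $C$ large. Differentiate $\sum_{i,j}m_im_j\Phi_i\Phi'_jh(x_{ij})$ and integrate over $J$.

The boundary terms are $O^*(w_0w_U)$. The part $v_j\cdot\nabla_x$ of $D_j$ vanishes wherever $\Phi_ih(x_{ij})\ne0$. By Lemma 3.2, (3.5) and $|F|\le\tau e$, the remaining terms of type $D$ and $\mathcal R$ contribute

$$
O^*\big((1+\tau|U|)\tau^{1/2}w_0w_U\big).
$$

By (3.11) and (3.6), the two exchange terms contribute $O^*(\eta^2N_U)$.

Finally, $u_{ij}\cdot\nabla h=|U|\partial_1h+O(L/r_{ij})$. By (3.10), replacing the weights by their profiles in this term costs $O^*(\eta^2|U|N_U)$. Dividing by $|U|$ proves (3.17).

**Step 2.** For (i), take $H=\zeta(z/2)$ and $h=\zeta\,\partial_1\psi_0$. By (3.15), $1/r\le C\partial_1h+CL$ on $B(0,2)$. The constant term contributes at most $CL\tau w_0w_U$.

Multiply by $q_U$ and sum over $U$. By (3.3), $\sum_Uq_U(\tau+|U|^{-1})w_U\le C$. The coefficient of $N_U$ in (3.17) is at most $C/L$, so (3.16) gives (i).

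**Step 3.** For (ii), decompose $F_i$ using $\vartheta$. The terms with $|U|<L^2$ contribute $O^*(\eta^2\mathcal Ew_0)$. For the others, take

$$
h_1(x)=\int_{|x|}^\infty\kappa(s)\,s\,ds,\qquad h_2(x)=\zeta(x)\arctan\frac{x_1}{(x_2^2+b_0^2)^{1/2}} .
$$

Both are allowed in (3.17). They satisfy $\kappa x_1=-\partial_1h_1$ and $|\kappa x_2|\le2\partial_1h_2+C\mathbf 1_{|x|\le1}$. Thus

$$
|\Pi_U(\kappa x)|\le|\Pi_U(\partial_1h_1)|+2|\Pi_U(\partial_1h_2)|+C\tau w_0w_U .
$$

Multiply by $\eta^2$ and sum over $U$. Use (3.3), (3.16) and $\eta^2(|U|^{-1}+\eta^2)\le2\eta q_U$. The result is at most

$$
C\tau w_0+L^C(\eta+\tau^{3/2}+\eta\mathcal E)w_0\le C\tau w_0 .\qquad∎
$$

### 3.4. Convex test functions

Repulsive forces have a favourable sign against any convex function of position. We now show that this survives localization.

Call $\psi:\mathbb R\times\mathbb R^2\to\mathbb R$ *admissible* if it is smooth, convex and $1$-Lipschitz, and

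$$
\int_J\sup_{|x|\le L^4}|D^2\psi(t,x)|\,dt\le e^{3L}.
$$

Fix such a function. Write $D^2\psi[W]=D^2\psi[W,W]$ and

$$
\beta(\Xi,\Xi')=\psi(\Xi')-\psi(\Xi)-\nabla\psi(\Xi)\cdot(\Xi'-\Xi)\ge0 .
$$

For $z\in\mathbb Z^4$ with $|z|\le L^3$, let $\Phi^z$ be the weight of $\zeta((\cdot-z)/4)$. Then $0\le\Phi^z\le1$, and $\Phi_i^z\ge1/2$ when $|z_i-z|\le1$.

Take centres $z^1,\dots,z^k$ and real coefficients with $\sum_a|c_a|\le2$. For a multi-index $\mathbf i=(i_1,\dots,i_k)$, set

$$
p_{\mathbf i}=\prod_am_{i_a}\Phi^{z^a}_{i_a},\qquad\Xi_{\mathbf i}=\Big(t,\sum_ac_ax_{i_a}\Big).
$$

Let $\Xi^{a,j}_{\mathbf i}$ be obtained by replacing $i_a$ with $j$. Define

$$
\mathcal K=\int_J\sum_{\mathbf i}p_{\mathbf i}\Big\{D^2\psi(\Xi_{\mathbf i})[\dot\Xi_{\mathbf i}]+\eta^2\sum_a\sum_{j\sim i_a}m_j\kappa_{i_aj}\,\beta(\Xi_{\mathbf i},\Xi_{\mathbf i}^{a,j})\Big\}\,dt.\tag{3.18}
$$

Every term is nonnegative.

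**Lemma 3.4.** *If $k\le2$ and all $|z^a|\le2L^2$, then $\mathcal K\lesssim w_0^k$.*

*Proof.* The errors at level $k$ will involve $k+1$ particles. Let $\mathcal K_n$ be the supremum of $\mathcal K/w_0^k$ over $k\le n+2$, all coefficients, and all centres with $|z^a|\le2L^2+C_1n$. Here $C_1$ is a large constant. We shall prove, uniformly for $n\le4L$, that

$$
\mathcal K_n\lesssim C^n+\eta\,\mathcal K_{n+1}.\tag{3.19}
$$

Admissibility and (3.2) give the crude bound $\mathcal K_n\lesssim C^ne^{3L}$ in this range. Since $CL^C\eta\le e^{-1}$, iterating (3.19) $\lfloor4L\rfloor$ times yields $\mathcal K_0\lesssim1$.

Fix data allowed in $\mathcal K_n$. A term is *negligible* if its absolute value has integral $O^*((C^n+\eta\mathcal K_{n+1})w_0^k)$ over $J$. We write $\simeq$ for equality up to such terms. Factors $k^2$ are harmless, since $k\lesssim1$.

When working on one slot $a$, we freeze the other indices. Expressions are then understood to be multiplied by the other factors of $p_{\mathbf i}$ and summed. The active indices $i,j$ are within distance $C$ of $z^a$. We write $\Phi=\Phi^{z^a}$, $\psi_i=\psi(\Xi_i)$, $\psi_{ij}=\psi_i-\psi_j$, and

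$$
\Delta=\Xi_i-\Xi_j=(0,c_ax_{ij}),\qquad\Xi_s=s\Xi_i+(1-s)\Xi_j,\qquad\omega_{ij}=\int_0^1D^2\psi(\Xi_s)[\dot\Xi_s,\Delta]\,ds .
$$

Note that $|\psi_{ij}|\le2|x_{ij}|$ and $|\dot\psi_i|\lesssim1$.

**Step 1. Three negligible quantities.**

(a) The sums $\sum_im_i(|D_i|+|\mathcal R_i|)$ and $\eta\sum_im_ie_i$ are negligible, by Lemma 3.2 and (3.5).

(b) The sum $\eta^2\sum_{i\sim j}m_im_j\kappa_{ij}|x_{ij}||\omega_{ij}|$ is negligible. Indeed, $\kappa|x|^2\le1$ and the Cauchy–Schwarz inequality give

$$
\eta^2\kappa_{ij}|x_{ij}||\omega_{ij}|\le\eta\int_0^1\Big(D^2\psi(\Xi_s)[\dot\Xi_s]+\eta^2\kappa_{ij}D^2\psi(\Xi_s)[\Delta]\Big)ds .
$$

The first term is of the first type in (3.18), with slot $a$ split into two slots of coefficients $sc_a$ and $(1-s)c_a$. The second is of the second type, because

$$
\int_0^1D^2\psi(\Xi_s)[\Delta]\,ds=\beta(\Xi_i,\Xi_j)+\beta(\Xi_j,\Xi_i).
$$

The indicator of $B(z^a,C)$ is bounded by twice the sum of a bounded number of weights $\Phi^z$. So the time integral is at most $C\eta\mathcal K_{n+1}w_0^k$.

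(c) Let a second slot $a'$ also be active, with indices $i',j'$, and mark its quantities by primes. The mixed difference of $\psi$ in the two slots is

$$
\square=\int_0^1\!\!\int_0^1D^2\psi(\Xi_{s,s'})[\Delta,\Delta']\,ds\,ds' .
$$

Then the following sum is negligible:

$$
\eta^4\sum_{i'\sim j'}\sum_{i,j}m_{i'}m_{j'}m_im_j\,\kappa'|x'|\,\kappa|x|\,|\square| .
$$

If $(i,j)$ is fast, use $|\square|\le4|x'|$ and (a). If it is slow, use

$$
\kappa'|x'|\,\kappa|x|\,\big|D^2\psi[\Delta,\Delta']\big|\le\kappa\,D^2\psi[\Delta]+\kappa'D^2\psi[\Delta'] .
$$

As in (b), each term is of the second type in (3.18) for one slot, the other slot being split. The time integral is at most $C\eta^2\mathcal K_{n+1}w_0^k$.

**Step 2. The virial functional.** Let $\mathcal M=\sum_{\mathbf i}p_{\mathbf i}\frac d{dt}\psi(\Xi_{\mathbf i})$. Its derivative consists of the first term of (3.18) and, for each slot, a force term and a term containing $\dot\Phi$.

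By (3.1) and (a), the force term is

$$
\simeq\eta^2\sum_{i\sim j}m_im_j\Phi_i\kappa_{ij}\big(\beta(\Xi_i,\Xi_j)+\psi_{ij}\big).
$$

The part containing $\beta$ is the second term of (3.18). In the other part, symmetrize and use $\Phi_i-\Phi_j=u_{ij}\cdot G_{ij}+O(d_{ij})$ together with (3.12). The term $\sum_im_i\dot\Phi_i\dot\psi_i$ reduces by (a) to its exchange part, given by (3.11). Hence $\dot{\mathcal M}$ equals the integrand of $\mathcal K$ plus $\sum_a\mathcal B_a$, up to negligible terms, where

$$
\mathcal B_a=\frac{\eta^2}2\sum_{i\sim j}m_im_j\kappa_{ij}\,G_{ij}\cdot\big(u_{ij}\psi_{ij}+x_{ij}\dot\psi_{ij}\big).
$$

Set $y_{ij}=\gamma(x_{ij})x_{ij}\psi_{ij}$. This is a symmetric tame kernel in $(x_i,x_j)$. For a slow pair with $x=x_{ij}\ne0$, write $u_{ij}=u=\alpha x+u^\perp$. Differentiating $\psi_{ij}=\int_0^1\nabla\psi(\Xi_s)\cdot\Delta\,ds$ gives

$$
\dot\psi_{ij}=\alpha\psi_{ij}+\omega_{ij}+O(|u^\perp|).
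$$

By (3.8) and $\gamma\le L\kappa$, both $\frac12\kappa(u\psi_{ij}+x\dot\psi_{ij})$ and $\dot y_{ij}$ are therefore equal to

$$
\alpha\kappa x\,\psi_{ij}+O^*\big(\kappa|x||\omega_{ij}|+\kappa|x\wedge u|+1\big).
$$

Both vanish when $x=0$. Using (a), (b) and the symmetry of $y$, we conclude that

$$
\mathcal B_a\simeq\eta^2\sum_{i\sim j}m_im_j\,G_i\cdot\dot y_{ij}.\tag{3.20}
$$

**Step 3. The corrector.** Let $\hat G$ be the vector weight of $\nabla_v[\zeta((\cdot-z^a)/4)]$. Let $\hat\Phi$ be the weight of $\zeta((\cdot-z^a)/C)$, with $C$ large. Up to Gaussian tails, $\hat G_i\hat\Phi_j=G_i$ for $i\sim j$. Define

$$
\mathcal C_a=\eta^2\sum_{i,j}m_im_j\,\hat\Phi_j\,\hat G_i\cdot y_{ij}.
$$

Its derivative has three kinds of terms.

- When the derivative falls on $y_{ij}$, the slow pairs give the right side of (3.20). For fast pairs $|\dot y_{ij}|\lesssim1/r_{ij}$ and $1<|u_{ij}|\le C$, so (a) applies.
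- When it falls on $\hat G$ or $\hat\Phi$, the parts $D$ and $\mathcal R$ are negligible by (a). The exchange parts are negligible by (3.11), (3.7) and (a).
- When it falls on the weight of another slot, the parts $D$ and $\mathcal R$ are again negligible. The exchange part is negligible by (3.11) and (c).

Thus $\frac d{dt}(\mathcal M-\sum_a\mathcal C_a)$ equals the integrand of $\mathcal K$, up to negligible terms. Since $|\mathcal M|+\sum_a|\mathcal C_a|\lesssim C^nw_0^k$, integration over $J$ gives (3.19). ∎

### 3.5. Proof of Proposition 3.1

We use Serre's inequality [18] in the following form, and recall his argument.

**Lemma 3.5.** *Let $\mathsf T$ be a bounded, compactly supported, measurable field of nonnegative symmetric $3\times3$ matrices on $\mathbb R^3$. Suppose that $\int\mathsf T:D^2\psi\le B$ for all smooth convex $1$-Lipschitz $\psi$. Then $\int(\det\mathsf T)^{1/2}\le CB^{3/2}$.*

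*Proof.* Let $I=\int(\det\mathsf T)^{1/2}$, which we may assume positive. By Brenier's theorem [2], there is a convex $1$-Lipschitz $\psi$ whose gradient sends $(\det\mathsf T)^{1/2}/I$ to the uniform probability on the unit ball. By McCann [21], its almost everywhere Hessian satisfies

$$
\det D^2\psi=\frac{4\pi}{3I}(\det\mathsf T)^{1/2}\qquad\text{a.e. on }\{\det\mathsf T>0\}.
$$

Mollify $\psi$ and apply Fatou's lemma. The arithmetic–geometric mean inequality then gives

$$
B\ge3\int(\det\mathsf T\,\det D^2\psi)^{1/3}=3(4\pi/3)^{1/3}I^{2/3}.\qquad∎
$$

We now bound the three sums in (3.4), multiplied by $m_i$, summed over $|z_i|\le1$ and integrated over $J$.

**Step 1. The first and third sums.** Apply Lemma 3.4 with $\psi=\psi_0(x)/(CL)$, coefficients $(1,-1)$, $z^1=0$, and all $|z^2|\le2L^2$. By (3.15), the first term of (3.18) gives

$$
\int_J\sum_{|z_i|\le1}\ \sum_{|x_{ij}|\le2,\ |v_j|\le L^2+1}m_im_j\frac{|u_{ij}|^2}{r_{ij}}\,dt\lesssim w_0^2 .
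$$

For these pairs $q_{ij}\le Cw_0^{-1/4}|u_{ij}|^2$. Together with Lemma 3.3(i), this bounds the first sum by $(L^C+C\mathcal E/L)w_0$.

For $i\sim j$ and $|x_{il}|\le2$, (3.15) also gives

$$
\beta\big((t,x_{il}),(t,x_{jl})\big)\ge\frac1{CL}\,\frac{|x_{ij}|^2}{r_{il}+|x_{ij}|}.
$$

So the second term of (3.18) bounds the third sum by $O^*(w_0)$.

**Step 2. The second sum.** Fix $b=2^nb_0\le2$. Let $\varrho_b$ be the probability density on $\mathbb R^2$ proportional to $\zeta(\cdot/2b)$. Put $\mathcal I=\{i:|z_i|\le3\}$. For $t\in J$ define

$$
\begin{aligned}
\mathsf T(t,y)={}&\sum_{i\in\mathcal I}m_i(1,v_i)^{\otimes2}\varrho_b(y-x_i)\\
&+\eta^2\sum_{\substack{i,j\in\mathcal I\\i\sim j}}m_im_j\kappa_{ij}(0,x_{ij})^{\otimes2}\int_0^1\varrho_b\big(y-sx_i-(1-s)x_j\big)\,ds,
\end{aligned}
$$

and set $\mathsf T=0$ for $t\notin J$.

If $\psi$ is smooth, convex and $1$-Lipschitz, its spatial mollification $\psi*\varrho_b$ is admissible. Indeed, by the divergence theorem,

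$$
\int_J\sup_{|x|\le L^4}|D^2(\psi*\varrho_b)|\,dt\le\frac C{b^2}\int_{J\times B(0,2L^4)}\operatorname{tr}D^2\psi\le\frac{CL^8}{b^2}\le e^{3L}.
$$

Lemma 3.4 with $k=1$ and $c_1=1$ gives $\int\mathsf T:D^2\psi\lesssim w_0$. By Lemma 3.5,

$$
\int(\det\mathsf T)^{1/2}\lesssim w_0^{3/2}\le w_0.\tag{3.21}
$$

We bound the determinant from below. Fix $(t,y)$ such that $\mathcal I_y=\{i\in\mathcal I:|x_i-y|\le b\}$ is nonempty. With all indices in $\mathcal I_y$, set

$$
m=\sum_im_i,\qquad P=\sum_{i,j}m_im_j\,u_{ij}^{\otimes2},\qquad Y=\sum_{i\sim j}m_im_j\kappa_{ij}\,x_{ij}^{\otimes2}.
$$

Then

$$
Cb^2\,\mathsf T\ge\sum_im_i(1,v_i)^{\otimes2}+\eta^2\operatorname{diag}(0,Y).
$$

By Schur's formula, the right side has determinant $m\det(P/(2m)+\eta^2Y)$. In an orthonormal basis diagonalizing $Y$, this is at least

$$
\frac{\eta^2}2(Y_{11}P_{22}+Y_{22}P_{11})\ge\frac{\eta^2}4\Big(\sum_{i\sim j}m_im_j\sqrt{\kappa_{ij}}\,|x_{ij}\wedge u_{ij}|\Big)^2,
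$$

where the last step is the Cauchy–Schwarz inequality.

A pair in $\mathcal I$ with $b/2<r_{ij}\le b$ lies in $\mathcal I_y$ for a set of $y$ of area at least $b^2/C$. It also satisfies $\kappa_{ij}\le2\sqrt{\kappa_{ij}}/b$. Hence (3.21) implies

$$
\eta\int_J\sum_{\substack{i,j\in\mathcal I,\ i\sim j\\b/2<r_{ij}\le b}}m_im_j\kappa_{ij}|x_{ij}\wedge u_{ij}|\,dt\lesssim w_0 .
$$

There are at most $CL$ values of $b$, so the second sum is $O^*(w_0)$.

Collecting the bounds gives $\mathcal E\le L^C+C\mathcal E/L$, and therefore $\mathcal E\lesssim1$. ∎

### 3.6. Proof of Proposition 2.2

Let $\varphi=\rho^4\phi_s$. In rescaled variables, $|D^n\varphi|\le C(\eta/\rho)^n$ for $n\le5$. Put $W=(\rho/\eta)^4w(Z_0)$. By (3.2), the support of $\varphi$ carries mass at most $CW$. We must show that

$$
\Big|\Big[\sum_im_i\varphi(z_i)\Big]_{t_0}^{t_1}\Big|\le C\tau\log\frac1\eta\cdot\frac\eta\rho\,W.\tag{3.22}
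$$

Take $R=1$ if $\rho\le\eta^{1/2}$, and $R=\eta^{-1/2}$ otherwise. Choose a partition of unity at physical scale $R\eta$ at time $t_0$, and transport it by $\mathcal Z$. This splits $\varphi$ into at most $C(\rho/(R\eta))^4$ pieces.

Each piece $H$ is constant along characteristics. In a suitable frame, with $w_0\le Cw(Z_0)$, it is a profile of size $R$ centred at the origin. Apply Lemma 3.2 to it. The exchange terms sum to zero by (3.11). Using (3.10), (3.5) and Proposition 3.1, we get

$$
\Big[\sum_im_iH(z_i)\Big]_{t_0}^{t_1}=\int_J\sum_im_i\Big(\frac{(E^\eta-E)(X_i)}\eta+F_i\Big)\cdot\nabla_vH(z_i)\,dt+O^*\big((\eta R^{-2}+\eta^2R)R^4w_0\big).
$$

Sum over the pieces. The gradients add up to $\nabla_v\varphi$, and the errors add up to $O^*((\eta R^{-2}+\eta^2R)W)$. This is $O^*(\eta W)$ when $\rho\le\eta^{1/2}$, and $O^*(\eta^{3/2}W)$ otherwise. In both cases it is at most $\tau(\eta/\rho)W$.

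By Lemma 2.1, the term containing $E^\eta-E$ is bounded by the right side of (3.22).

For the term containing $F_i$, split the components of $(\rho/\eta)\nabla_v\varphi$ with a transported partition of unity at physical scale $\eta$. This gives at most $C(\rho/\eta)^4$ profiles of size $1$. Lemma 3.3(ii) yields

$$
\Big|\int_J\sum_im_iF_i\cdot\nabla_v\varphi(z_i)\,dt\Big|\le C\tau\frac\eta\rho W .
$$

This proves (3.22), and with it Proposition 2.2 and Theorem 1.2. ∎

## Appendix A. Necessity of the exponential threshold

We prove Proposition 1.4. Let $N=2n$. There are $n$ points in the support of $f_0$ whose empirical measure is within $Cn^{-1/4}$ of $f_0$, see [5]. Order them by their first spatial coordinate, and add $kn^{-2}$ to that coordinate of the $k$-th point. Their positions are then at least $n^{-2}$ apart. Replace each point by two particles of mass $1/N$ with the same velocity, at distance $e^{-N}$ from each other.

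We work up to time $t_N=n^{-10}$, as long as all speeds are below a large constant. Distinct pairs stay at least $n^{-2}/2$ apart. The force on a pair from the other particles is therefore $O(n^2)$, with Lipschitz constant $O(n^4)$. The mean velocity of a pair changes by $O(n^{-8})$, and its relative position $y$ satisfies

$$
\ddot y=\frac2NK_\varepsilon(y)+O(n^4|y|),\qquad|y|\le Cn^{-10}.
$$

While $|y|\ge\varepsilon$, this gives $\frac{d^2}{dt^2}|y|^2\ge2/N$. Since $\dot y(0)=0$, the distance increases, the cut-off is never active, and $|y(t)|\ge t/\sqrt N$. The energy identity gives

$$
|\dot y|^2=\frac4N\log\big(e^N|y|\big)+o(1).
$$

In particular $|\dot y|^2\le5$, so the speed bound persists up to $t_N$. At that time $|\dot y|^2=4+o(1)$, uniformly over the pairs. Consequently

$$
\langle\mu_{t_N},|V|^2\rangle\longrightarrow\langle f_0,|V|^2\rangle+1 .
$$

All these measures are supported in a fixed compact set, and $f_{t_N}\to f_0$. Hence $\liminf_N d(\mu_{t_N},f_{t_N})>0$. ∎
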